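\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Af}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ia}{\mathfrak{a}}
\newcommand{\ik}{\mathfrak{k}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
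\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\parindent0pt
\parskip1ex
\title{\bf Conjugation by pattern groups on nilpotent matrices is universal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the conjugation action on nilpotent matrices of the unipotent subgroups of $\GL_n(\mathbf{C})$ that are normalized by the diagonal torus. We show that their invariant rings are universal: the invariant ring of an arbitrary group acting on an arbitrary normal variety is a quotient of the invariant ring of a commutative such subgroup, acting on the $2$-nilpotent matrices or on the nilpotent cone. For actions of Nagata's type with rational coefficients, the given ring appears exactly, up to a smooth factor, as a localization of a ring of invariants of vectors and covectors. Furthermore, if a one-dimensional diagonal torus is adjoined to the group, then no algorithm decides whether two $2$-nilpotent matrices are separated by invariants.
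\end{abstract}

\section{Introduction}\label{intro}
Subgroups of $\GL_n$ act by conjugation on the variety $\N_n^{(k)}$ of complex $n\times n$-matrices $N$ with $N^k=0$. For non-reductive subgroups, these actions are a testing ground for invariant theory. A.~Melnikov \cite{Me} and M.~Boos and M.~Reineke \cite{BoRe} describe the finitely many Borel-orbits of $2$-nilpotent matrices. In \cite{Bo}, M.~Boos finds determinants that span the invariant ring of the standard unipotent subgroup $U$ on the nilpotent cone, and relates the algebraic quotient to a toric variety.

This quotient exists because $U$ has finitely generated invariants on every affine $\GL_n$-variety. By M.~Nagata's counterexample to Hilbert's fourteenth problem \cite{Na}, an arbitrary unipotent subgroup does not. Nagata's groups are cut out of a space of matrices by linear equations with carefully chosen coefficients. The natural candidates for a theory like that of $U$ are therefore the groups whose definition involves no coefficients at all. These are the \textit{pattern groups}, which are obtained from $U$ by requiring certain entries to vanish; equivalently, they are the closed subgroups of $U$ that are normalized by the diagonal torus.

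In the late 1970s, V.~Popov and K.~Pommerening conjectured that every pattern group has finitely generated invariants on every affine $\GL_n$-variety, and likewise for other reductive groups. This holds for unipotent radicals of parabolic subgroups (see \cite{Gr}), for the groups treated by K.~Pommerening \cite{Po}, and for $n\leq 5$ by work of L.~Tan \cite{Ta}. G.~B\'erczi \cite{Be} proves it for the groups that are closed under left or right Borel action, extending work of A.~A'Campo-Neuen, and gives an account of the history.

In this work, we determine how complicated the invariant rings of pattern groups can be. It turns out that they contain all of Hilbert's fourteenth problem. Our main result (Corollary \ref{allinv}) reads as follows.

\textit{Let $G$ be any group of automorphisms of an irreducible normal complex variety $V$. Then there is a commutative pattern group $H\subseteq\GL_n$, such that $\mathbf{C}[V]^G$ is a quotient of $\mathbf{C}[\N_n^{(k)}]^H$ for every $k\geq 2$.}

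In particular, each counterexample to Hilbert's fourteenth problem on a normal variety yields one to the Popov--Pommerening conjecture, and it does so on a variety on which the Borel subgroup has finitely many orbits.

The proof has two independent parts. The first one removes coefficients. In Section \ref{networks}, we translate linear equations with rational coefficients into labelled trees, and in Section \ref{patterns} we turn such a tree into a pattern group. For the translation actions, which include those of Nagata's type, this recovers the given invariant ring exactly, up to a smooth factor (Theorem \ref{exact}). The second part is a criterion for extending functions from a quasi-affine variety to a vector bundle, which we prove in Section \ref{extension}. Both parts are combined in Section \ref{universal}. Since the construction is effective, it also has an algorithmic consequence: in Section \ref{separation}, we show that separation by invariants is undecidable for connected subgroups normalized by the diagonal torus (Theorem \ref{undec}). For reductive groups, in contrast, invariant rings can be computed \cite{DK2}.

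Several ingredients are adaptations of known ideas. Lemma \ref{constants} is the classical construction of M\"obius and von Staudt, which also underlies Mn\"ev's universality theorem and R.~Vakil's ``Murphy's law'' \cite{Va}. The linear system \eqref{lininv} is that of bipartite rigidity in the sense of G.~Kalai, E.~Nevo and I.~Novik \cite{KNN}. Proposition \ref{extend} uses Newton's method in the form due to J.-C.~Tougeron and R.~Elkik \cite{El}. The construction in Section \ref{separation} is inspired by A.~Adler's use of Hilbert's tenth problem for differential equations \cite{Ad} and by the polynomial $\tau$-functions of cuspidal curves \cite{SW}.

\section{Theoretical background}
Let $K:=\mathbf{C}$. Varieties are reduced, but need not be irreducible, and $K[Y]$ denotes the ring of global regular functions on a variety $Y$. A point is called \textit{rational} if it is defined over $\QQ$.

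\subsection{Invariants of subgroups}
Let $I$ and $J$ be disjoint subsets of $\{1,\dots,n\}$ and let $E\subseteq J\times I$. We define
\[U_E:=\{1+t\mid t\in K^{n\times n},~t_{j,i}=0\textrm{ for }(j,i)\notin E\}.\]
The product of two such matrices $t$ vanishes, so $U_E$ is a commutative unipotent group which is normalized by the diagonal torus. We always order the indices such that $J$ precedes $I$; then $U_E$ is a pattern group.

\begin{lemma}\label{restrict}
Let $H\subseteq\GL_n$ be a subgroup. Then every $H$-invariant on $\N_n^{(k)}$ extends to an $H$-invariant on $K^{n\times n}$.
\end{lemma}
\begin{proof}
By complete reducibility, the restriction map from $K[K^{n\times n}]$ to $K[\N_n^{(k)}]$ has a $\GL_n$-equivariant linear section.
\end{proof}

The rings that occur in Hilbert's fourteenth problem are described by the following theorem, which goes back to M.~Nagata; we use the version of J.~Winkelmann \cite[Theorem 2]{Wi}.

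\begin{theorem}\label{winkel}
Let $V$ be an irreducible normal variety and let $L$ be a subfield of $K(V)$ containing $K$. Then $K[V]\cap L\cong K[Y]$ for a quasi-affine variety $Y$.
\end{theorem}
Note that $Y$ is normal, since $K[V]\cap L$ is integrally closed.

\subsection{Translation actions}\label{translations}
Let $\B$ be a normal noetherian domain containing $K$, with field of fractions $\mathcal{K}$, and let $\Theta\in\B^{c\times b}$. The group $\Ga^c$ acts on $\B[v]=\B[v_1,\dots,v_b]$ by $v\mapsto v+t\Theta$, where $v$ and $t$ are row vectors. The linear invariants are the forms $vw$, where $w$ lies in
\[M:=\{w\in\B^b\mid\Theta w=0\}.\]
They need not generate the invariant ring, but they determine it.

\begin{lemma}\label{reflexive}
The invariant ring equals
\[\R_{\B}(M):=\bigcap_{\mathfrak{p}}\Sym_{\B_{\mathfrak{p}}}(M_{\mathfrak{p}})\subseteq\Sym_{\mathcal{K}}(M\otimes\mathcal{K}),\]
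where $\mathfrak{p}$ runs through the prime ideals of height at most $1$.
\end{lemma}
\begin{proof}
A polynomial is invariant if and only if its derivatives in the directions of the rows of $\Theta$ vanish. Hence the invariants in $\mathcal{K}[v]$ form the ring $\Sym(M\otimes\mathcal{K})$. Since $\B^b/M$ is torsion-free, $M_{\mathfrak{p}}$ is a direct summand of $\B_{\mathfrak{p}}^b$, and so $\Sym(M\otimes\mathcal{K})\cap\B_{\mathfrak{p}}[v]=\Sym(M_{\mathfrak{p}})$. The claim follows from $\B=\bigcap_{\mathfrak{p}}\B_{\mathfrak{p}}$.
\end{proof}

The ring $\R_{\B}(M)$ depends functorially on the abstract module $M$. In particular, split surjections of modules induce surjections of rings. If a $\B$-linear substitution of variables maps $M$ into the module $M'$ of another such action, then it restricts to the induced map $\R_{\B}(M)\rightarrow\R_{\B}(M')$, as one sees over $\mathcal{K}$. Adding variables on which the group acts trivially, we obtain $\R_{\B}(M\oplus\B^r)=\R_{\B}(M)[y_1,\dots,y_r]$.

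A \textit{translation datum} is a tuple $A=(A_1,\dots,A_c)$ of matrices $A_\nu\in\QQ^{a\times b}$, where $a,b\geq1$. It defines a linear action of $\Ga^c$ on $K^a\times K^b$ by
\[t.(x,v):=\Big(x,~v+\sum_{\nu}t_\nu\,xA_\nu\Big).\]
We denote its invariant ring by $R_A\subseteq K[x,v]$ and its module of linear invariants by
\[M_A:=\{w\in K[x_1,\dots,x_a]^b\mid xA_\nu w=0\textrm{ for all }\nu\}.\]
The actions of Nagata's type are those for which all $A_\nu$ are diagonal. Examples with rational coefficients for which $R_A$ is not finitely generated can be found in \cite{To}.

\subsection{Further tools}\label{tools}
We make use of three more standard results.
\begin{enumerate}
\item Let $\Q$ be a finitely generated graded module over a standard graded polynomial ring. If $d$ is at least the Castelnuovo--Mumford regularity of $\Q$, then $\Q_{\geq d}$ is generated by a basis of $\Q_d$, and the relations between these generators are generated by linear ones \cite{EG}.
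\item If $D$ is a nef and big divisor on a smooth complex projective surface $S$, then $H^1(S,K_S+D)=0$ (Kawamata--Viehweg vanishing, see \cite[Theorem 4.3.1]{La}).
\item No algorithm decides whether a given polynomial with integer coefficients has a zero with coordinates in $\mathbf{N}=\{0,1,2,\dots\}$ (see \cite{Ma}).
\end{enumerate}

\section{Translation to a combinatorial setup}\label{networks}
We fix $m\geq3$ and regard the elements of $K^m$ as columns. Let $\ell_1,\dots,\ell_m$ be the standard row vectors and put
\[\ell_0:=\ell_1+\dots+\ell_m,\qquad \ell_*:=(x_1,\dots,x_m),\qquad\Lambda:=\{0,1,\dots,m,*\},\]
where the $x_i$ are indeterminates.

A \textit{network} consists of a finite set $J_0$ of \textit{nodes} with a \textit{root} $\rho$, a set $\T$ of three-element subsets of $J_0$, called \textit{triples}, and a set of \textit{labels} $\Lambda_j\subseteq\Lambda$ for each node $j$. We require that $(J_0,\T)$ can be built from the single node $\rho$ by repeatedly adding a triple which consists of one old node and two new nodes. We can \textit{graft} one network onto a node $j$ of another by identifying its root with $j$ and uniting the two label sets; the result is again a network.

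A \textit{solution} is a family of vectors $\gamma_j\in K[x_1,\dots,x_m]^m$, indexed by the nodes, such that
\begin{equation}\label{neteq}
\sum_{j\in\tau}\gamma_j=0~~(\tau\in\T),\qquad\ell_i\gamma_j=0~~(j\in J_0,~i\in\Lambda_j).
\end{equation}
The solutions form a module $\Sol$ over $K[x_1,\dots,x_m]$. If the label $*$ does not occur, then $\Sol$ is obtained from the vector space of constant solutions by extending scalars. In this case, we say that the network \textit{defines} the subspace of $K^m$ that consists of the values $\gamma_\rho$ of its constant solutions.

\begin{lemma}\label{constants}
Every subspace of $K^m$ that is spanned by rational vectors is defined by a network.
\end{lemma}
\begin{proof}
Networks with one node define the zero space and the lines $\langle e_i\rangle$ and $\langle e_i-e_j\rangle$. Grafting one network onto the root of another defines the intersection of the two subspaces. Grafting them onto the two new nodes of a single triple defines the sum. It remains to obtain all rational lines by sums and intersections.

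For $i\neq j$, let $G_{ij}$ be the set of all $c\in\QQ$ for which $\langle e_i-ce_j\rangle$ is defined by a network; it contains $0$ and $1$. For distinct $i,j,l$, the identity
\[\langle e_i-ce_j,~e_j-c'e_l\rangle\cap\langle e_i,e_l\rangle=\langle e_i-cc'e_l\rangle\]
gives $G_{ij}G_{jl}\subseteq G_{il}$. Since $m\geq3$, all $G_{ij}$ coincide with one set $G$. This set is closed under products and, by exchanging $i$ and $j$, under inverting non-zero elements. Next,
\[\langle e_i-ce_j,~e_j-e_l\rangle\cap\langle e_i-e_l,~e_j\rangle=\langle e_i-(c-1)e_j-e_l\rangle.\]
Adding $\langle e_l\rangle$ and intersecting with $\langle e_i,e_j\rangle$ shows that $c\in G$ implies $c-1\in G$. Thus, $G=\QQ$. Finally, the line spanned by $e_i-\sum_{j\neq i}c_je_j$ is the intersection of the spaces $\langle e_i-c_je_j\rangle+\sum_{l\neq i,j}\langle e_l\rangle$ for $j\neq i$.
\end{proof}

Now let $A$ be a translation datum. We put $m:=a+b+1$ and write vectors according to the decomposition $K^m=K^a\oplus K^b\oplus K$.

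\begin{proposition}\label{netmodule}
There is a network, such that every solution fulfills $\gamma_\rho=(0,w,0)$ for some $w$, and such that $\gamma\mapsto w$ is a split surjection
\[\Sol\rightarrow M_A\otimes_K K[x_{a+1},\dots,x_m]\]
with a free kernel of finite rank.
\end{proposition}
\begin{proof}
We start with the root and one triple $\{\rho,j_\nu,j'_\nu\}$ for each $\nu$. By Lemma \ref{constants}, we can graft networks onto $\rho$, $j_\nu$ and $j'_\nu$ which define the spaces
\[0\oplus K^b\oplus0,\qquad K^a\oplus0\oplus0\qquad\textrm{and}\qquad\{(A_\nu w,w,0)\mid w\in K^b\},\]
respectively. Every constant solution of the resulting network fulfills
\[\gamma_\rho=(0,w,0),\qquad\gamma_{j'_\nu}=-(A_\nu w,w,0),\qquad\gamma_{j_\nu}=(A_\nu w,0,0)\]
for some $w\in K^b$, and every $w$ occurs. Hence the space of constant solutions is isomorphic to $K^b\oplus\Sigma$, where $\Sigma$ is the subspace given by $w=0$.

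We now add the label $*$ at each node $j_\nu$. This imposes the equations $(x_1,\dots,x_a)A_\nu w=0$ on $(K^b\oplus\Sigma)\otimes K[x_1,\dots,x_m]$, and these involve the first summand only.
\end{proof}

\section{$U_E$-conjugation on $\N_n^{(k)}$}\label{patterns}
We fix a translation datum $A$ and a network as in Proposition \ref{netmodule}. Let $o_1$ and $o_2$ be new symbols and define
\[I:=\Lambda\sqcup(\T\times\{1,\dots,m\}),\qquad J:=J_0\sqcup\{o_1,o_2\},\qquad n_0:=|I|+|J|.\]
Let $E\subseteq J\times I$ consist of the pairs
\begin{itemize}
\item $(o_1,i)$ and $(o_2,i)$ for $i\in\Lambda$,
\item $(j,i)$ for $j\in J_0$ and $i\in\Lambda_j$,
\item $(j,(\tau,l))$ for $\tau\in\T$, $j\in\tau$ and $1\leq l\leq m$.
\end{itemize}

\subsection{Vectors and covectors}
The group $\GL_{n_0}$ acts on the space $X:=K^{n_0\times m}\times K^{2\times n_0}$ of $m$ vectors and two covectors by $g.(\Phi,\Psi)=(g\Phi,\Psi g^{-1})$.

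\begin{theorem}\label{exact}
There are an invariant $f\in K[X]^{U_E}$ and a non-empty principal open subset $S$ of an affine space, such that
\[K[X]^{U_E}[f^{-1}]\cong R_A\otimes_K K[S].\]
\end{theorem}
\begin{proof}
For $i\in I$ and $j\in J$, we denote the rows of $\Phi$ by $u_i$ and $v_j$, and the columns of $\Psi$ by $\xi_i$ and $\theta_j$. An element $1+t\in U_E$ fixes all $u_i$ and $\theta_j$ and acts by
\[v_j\mapsto v_j+\sum_it_{j,i}u_i,\qquad\xi_i\mapsto\xi_i-\sum_jt_{j,i}\theta_j.\]
This is an action as in Subsection \ref{translations}. Let $\Phi_\tau$ be the square matrix with rows $u_{(\tau,1)},\dots,u_{(\tau,m)}$. We define $f$ to be the product of all $\det\Phi_\tau$, all $\det(\theta_j,\theta_{j'})$ with $j\neq j'$, and all maximal minors of the matrix with rows $u_0,\dots,u_m$. Let $C$ be the polynomial ring in the entries of all $\theta_j$ and all $u_i$ with $i\neq*$, localized at $f$, and let $\B:=C[u_*]$.

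By Lemma \ref{reflexive}, we have $K[X]^{U_E}[f^{-1}]=\R_{\B}(M)$. Here $M$ is the module of linear forms $\sum_jv_j\gamma_j+\sum_i\delta_i\xi_i$, with columns $\gamma_j\in\B^m$ and rows $\delta_i\in\B^2$, such that
\begin{equation}\label{lininv}
u_i\gamma_j=\delta_i\theta_j\qquad\textrm{for all }(j,i)\in E.
\end{equation}
We calculate $M$ in three steps.

\textbf{Step 1: The trivial solutions.} Each $Z\in\B^{m\times2}$ gives the solution $\gamma_j=Z\theta_j$, $\delta_i=u_iZ$ of \eqref{lininv}, whose linear form is $\tr(\Psi\Phi Z)$. Since the matrix $(\theta_{o_1},\theta_{o_2})$ is invertible, we obtain
\[M=\B^{m\times2}\oplus M',\qquad M':=\{(\gamma,\delta)\in M\mid\gamma_{o_1}=\gamma_{o_2}=0\}.\]
On $M'$, the equations of the pairs $(o_1,i)$ and $(o_2,i)$ say that $\delta_i=0$ for $i\in\Lambda$. The pairs of the second kind then give
\begin{equation}\label{labels}
u_i\gamma_j=0\qquad(j\in J_0,~i\in\Lambda_j).
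\end{equation}

\textbf{Step 2: The triples.} Any three of the $\theta_j$ fulfill a linear relation whose coefficients are their $2\times2$-minors, which are units of $C$. We can therefore choose units $\epsilon_j\in C$ for $j\in J_0$ with $\epsilon_\rho=1$ and
\[\sum_{j\in\tau}\epsilon_j\theta_j=0\qquad\textrm{for all }\tau\in\T.\]
Indeed, when a triple is added to the network, only one of its three coefficients has been chosen before, and we scale the relation accordingly.

Let $\Delta_\tau$ be the matrix with rows $\delta_{(\tau,1)},\dots,\delta_{(\tau,m)}$. It occurs only in the three equations $\Phi_\tau\gamma_j=\Delta_\tau\theta_j$ for $j\in\tau$. Two of them determine $\Delta_\tau$, and since $\Phi_\tau$ is invertible, the third one is then equivalent to
\begin{equation}\label{triples}
\sum_{j\in\tau}\epsilon_j\gamma_j=0.
\end{equation}
Thus, $M'$ is the module of all families $(\gamma_j)_{j\in J_0}$ that fulfill \eqref{labels} and \eqref{triples}.

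\textbf{Step 3: A base change.} We have $u_0=c_1u_1+\dots+c_mu_m$ with units $c_i\in C$. Let $g\in\GL_m(C)$ be the matrix with rows $c_iu_i$ and define $(x_1,\dots,x_m):=u_*g^{-1}$. Then $\B=C[x_1,\dots,x_m]$, and $\ell_ig$ is a unit multiple of $u_i$ for every $i\in\Lambda$. Hence \eqref{labels} and \eqref{triples} say precisely that the vectors $\epsilon_jg\gamma_j$ fulfill \eqref{neteq}, that is, $M'\cong\Sol\otimes_KC$.

Let $C':=C[x_{a+1},\dots,x_m]$. Proposition \ref{netmodule} yields $M\cong(M_A\otimes_KC')\oplus\B^r$ for some $r$, and therefore
\[\R_{\B}(M)\cong R_A\otimes_KC'[y_1,\dots,y_r].\qedhere\]
\end{proof}

\begin{example}
By a theorem of S.~Mukai \cite{Mu}, the Cox ring of the blow-up of $\PP^r$, where $r\geq2$, in finitely many distinct points which span $\PP^r$ is the invariant ring of an action of Nagata's type. Theorem \ref{exact} applies to every such configuration of rational points, however special its position.
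\end{example}

\subsection{Nilpotent matrices}
Let $n:=2+n_0+m$. We regard $\GL_{n_0}$, and thus $U_E$, as the middle diagonal block of $\GL_n$ and identify $X$ with the space of block matrices
\[\begin{pmatrix}0&\Psi&0\\0&0&\Phi\\0&0&0\end{pmatrix}\in K^{n\times n}.\]
Such a matrix is $2$-nilpotent if and only if $\Psi\Phi=0$. Both the inclusion of $X$ and the projection $K^{n\times n}\rightarrow X$ are $\GL_{n_0}$-equivariant.

\begin{theorem}\label{slice}
There is an affine-linear embedding $\iota\colon K^a\times K^b\rightarrow\N_n^{(2)}$ with rational coefficients, such that
\[\iota^*\big(K[\N_n^{(k)}]^{U_E}\big)=R_A\qquad\textrm{for every }k\geq2.\]
Furthermore, for each $d\in\mathbf{Z}$ there is a diagonal one-parameter subgroup $\lambda$ of $\GL_n$ with $\lambda(c)\,\iota(x,v)\,\lambda(c)^{-1}=\iota(cx,c^{-d}v)$.
\end{theorem}
\begin{proof}
We choose pairwise linearly independent rational vectors $\theta_j$ with $\theta_\rho+\theta_{o_1}+\theta_{o_2}=0$. The remaining entries of $\iota(x,v)\in X$ are
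\[u_i=\ell_i~~(0\leq i\leq m),\qquad u_{(\tau,l)}=\ell_l,\qquad u_*=(x,0,0),\]
\[v_\rho=v_{o_1}=v_{o_2}=(0,v,0),\]
and all other $v_j$ and all $\xi_i$ are zero. Then $\Psi\Phi=\sum_j\theta_jv_j+\sum_i\xi_iu_i=0$.

By Lemma \ref{restrict} and the equivariance of the inclusion and the projection, it suffices to show $\iota^*(K[X]^{U_E})=R_A$. As $\iota^*f$ is a non-zero constant, we may invert $f$. We keep the notation of the previous proof and write $\iota^*$ as a composition of two maps.

Let $\alpha_1,\alpha_2\in C$ be defined by $\theta_\rho+\alpha_1\theta_{o_1}+\alpha_2\theta_{o_2}=0$. The first map is the $\B$-linear substitution
\[v_\rho\mapsto(0,v,0)g,\qquad v_{o_1}\mapsto\alpha_1(0,v,0)g,\qquad v_{o_2}\mapsto\alpha_2(0,v,0)g,\]
which sends all other $v_j$ and all $\xi_i$ to zero. It annihilates $\Psi\Phi$, and thus the trivial solutions. An element of $M'$ with $g\gamma_\rho=(0,w,0)$ is sent to $vw$. Hence the substitution restricts to the split surjection $M\rightarrow M_A\otimes C'$, and it maps $\R_{\B}(M)$ onto $R_A\otimes C'$.

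The second map evaluates $C'$ at the chosen values of the $u_i$ and $\theta_j$ and at $x_{a+1}=\dots=x_m=0$. It maps $R_A\otimes C'$ onto $R_A$. At this point we have $g=1$ and $\alpha_1=\alpha_2=1$, so the composition is indeed $\iota^*$.

Finally, let $\lambda(c)$ have the entry $c^{-d}$ in the first block and at the indices in $J$, the entry $c$ at the index $*$, and the entry $1$ elsewhere. Conjugation by $\lambda(c)$ multiplies $u_*$ by $c$ and each $v_j$ by $c^{-d}$, and it fixes the other non-zero entries of $\iota(x,v)$.
\end{proof}

\section{An extension criterion}\label{extension}
Our next aim is to obtain arbitrary rings of functions from the rings $R_A$. The difficulty is that a function on a closed subvariety of a quasi-affine variety need not extend to the latter. We show that it does extend to a suitable affine bundle.

Let $\ia=(F_1,\dots,F_q)$ be an ideal of $K[s,t,x_1,\dots,x_N]$ and define
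\[\Omega:=\Af^{N+2}\setminus\{s=t=0\},\qquad Z:=V(\ia)\cap\Omega.\]
Throughout this section, we assume that \textit{the scheme $Z$ is smooth over $\Spec K[s,t]$}. For $e\geq1$, we consider
\[\W:=\{F_\mu=s^ez_\mu+t^ez'_\mu\textrm{ for }1\leq\mu\leq q\}\subseteq\Omega\times\Af^{2q}.\]
This is an $\Af^q$-bundle over $\Omega$, which is trivial over $\{s\neq0\}$ and over $\{t\neq0\}$. We identify $Z$ with its closed subvariety $\{z=z'=0\}$.

\begin{proposition}\label{extend}
For $e$ large enough, the restriction $K[\W]\rightarrow K[Z]$ is surjective.
\end{proposition}
\begin{proof}
By smoothness, the differential $\ia/\ia^2\rightarrow\bigoplus_i(K[s,t,x]/\ia)\,dx_i$ has a left inverse after inverting $t$. Clearing denominators, we find an integer $h\geq0$ and elements $P_1,\dots,P_N\in\ia$, such that
\begin{equation}\label{jacobi}
\sum_i\frac{\partial F_\mu}{\partial x_i}\,P_i\equiv t^hF_\mu\mod\ia^2\qquad\textrm{for all }\mu.
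\end{equation}
The same holds for $s$ in place of $t$, with other elements $P_i$, and we may use the same $h$. We prove the claim for every $e>2h$.

Let $\ik$ be the kernel of $K[\W]\rightarrow K[Z]$. If $t\kappa=s^\alpha\kappa'$ with $\kappa,\kappa'\in\ik$, then $\kappa/s^\alpha=\kappa'/t$ is regular on $\W$ and vanishes on $Z$. Thus, multiplication by $t$ is injective on $\ik/s^\alpha\ik$, and the same holds with $s$ and $t$ exchanged.

For $x'\in K[\W]^N$ and a polynomial $F$, we abbreviate $F(s,t,x')$ by $F(x')$. We say that $x'$ has \textit{precision} $(\alpha,\beta)$ if $x'_i-x_i\in\ik$ for all $i$ and
\[F(x')\in s^\alpha\ik+t^\beta\ik\qquad\textrm{for all }F\in\ia.\]
By the definition of $\W$, the tuple $x$ has precision $(e,e)$.

\textbf{Claim}: If $\alpha,\beta\geq e$ and there is a tuple of precision $(\alpha,\beta)$, then there are tuples of precision $(\alpha,\beta+1)$ and $(\alpha+1,\beta)$.

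By symmetry, it suffices to find the first one. Let $x'$ have precision $(\alpha,\beta)$. We write $P_i(x')\equiv t^\beta\kappa_i$ modulo $s^\alpha\ik$ with $\kappa_i\in\ik$ and define
\[x''_i:=x'_i-t^{\beta-h}\kappa_i,\qquad r_\mu:=F_\mu(x')-t^{\beta-h}\sum_i\frac{\partial F_\mu}{\partial x_i}(x')\,\kappa_i\in\ik.\]
Substituting $x'$ into \eqref{jacobi} gives $t^hr_\mu\in s^\alpha\ik+t^{2\beta}\ik$. We can cancel $t^h$ modulo $s^\alpha\ik$ and obtain $r_\mu\in s^\alpha\ik+t^{2\beta-h}\ik$. Taylor's formula shows $F_\mu(x'')-r_\mu\in t^{2\beta-2h}\ik$. Since $2\beta-2h\geq\beta+1$, the tuple $x''$ has precision $(\alpha,\beta+1)$, which proves the claim.

Now let $\varphi\in K[Z]$. For some $l$, there are polynomials $G_1$ and $G_2$, such that $\varphi=G_1/s^l$ on $\{s\neq0\}$, such that $\varphi=G_2/t^l$ on $\{t\neq0\}$, and such that $t^lG_1-s^lG_2\in\ia$. By the claim, there is a tuple $x'$ of precision $(l,l)$. Then
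\[t^lG_1(x')-s^lG_2(x')=t^l\kappa-s^l\kappa'\]
for some $\kappa,\kappa'\in\ik$. Therefore,
\[\frac{G_1(x')-\kappa}{s^l}=\frac{G_2(x')-\kappa'}{t^l}\]
is a regular function on $\W$, and it restricts to $\varphi$.
\end{proof}

\begin{corollary}\label{cone}
Assume in addition that the $F_\mu$ are homogeneous and have rational coefficients. Then there are a translation datum $A$ with $a=N+2$, an integer $d$ and a surjective homomorphism $\psi\colon R_A\rightarrow K[Z]$, such that
\begin{enumerate}
\item $\psi$ is $\Gm$-equivariant, where $c\in\Gm$ acts on $Z$ by scaling and on $K^a\times K^b$ by $(p,v)\mapsto(cp,c^{-d}v)$, and
\item for each rational point $p\in Z$, there is a $v\in\QQ^b$ with $\psi(F)(p)=F(p,v)$ for all $F\in R_A$.
\end{enumerate}
\end{corollary}
\begin{proof}
We choose $e$ as in Proposition \ref{extend} and consider the vector bundle
\[\V:=\{z_0F_\mu=s^ez_\mu+t^ez'_\mu\textrm{ for }1\leq\mu\leq q\}\subseteq\Omega\times\Af^{1+2q},\]
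which contains $\W$ as $\{z_0=1\}$. A function on $\W$ is a polynomial in the fibre coordinates over each of the two charts of $\Omega$. Homogenizing it with respect to $z_0$ in a sufficiently large degree extends it to $\V$. Thus, $K[\V]\rightarrow K[Z]$ is surjective. This map is equivariant if $\Gm$ acts with weight $1$ on $\Omega$, with weight $0$ on $z_0$, and with weight $\deg F_\mu-e$ on $z_\mu$ and $z'_\mu$.

It remains to identify $K[\V]$. Let $\Q$ be the module of solutions $(z_0,z,z')$ over $\QQ[s,t,x]$ of the equations of $\V$. It is graded: a solution has degree $d$ if $z_0$ has degree $d$ and $z_\mu,z'_\mu$ have degree $d+\deg F_\mu-e$. We choose $d$ as in Subsection \ref{tools} and a basis $\sigma_1,\dots,\sigma_b$ of $\Q_d$. The linear relations between the $\sigma_i$, evaluated at $p\in\Af^{N+2}$, are row vectors $pA_1,\dots,pA_c$. This defines $A$.

The modules $\Q$ and $\Q_{\geq d}$ agree away from the origin. Hence
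\[\Omega\times K^b\rightarrow\V,\qquad(p,v)\mapsto\sum_iv_i\sigma_i(p),\]
is a surjection of vector bundles whose kernel at $p$ is spanned by the $pA_\nu$. It is $\Gm$-equivariant and locally split, and its fibres are the $\Ga^c$-orbits. Since the complement of $\Omega$ has codimension $2$, we obtain
\[K[\V]=K[\Omega\times K^b]^{\Ga^c}=R_A.\]
For the second assertion, we take $v\in\QQ^b$ with $\sum_iv_i\sigma_i(p)=(1,0,0)$.
\end{proof}

\section{Universality of the invariant rings}\label{universal}
The smoothness assumption of Section \ref{extension} can always be achieved by adding variables.

\begin{lemma}\label{prepare}
Let $Y$ be a smooth locally closed subvariety of a projective space, defined over $\QQ$. Then there are a variety $Z$ as in Corollary \ref{cone} and an integer $r$, such that $Z$ is a $\Gm$-torsor over an open subset $Y'\subseteq Y\times\Af^{2r}$ which surjects onto $Y$ and whose complement has codimension $2$. If $Y$ is contained in a standard affine chart, then this torsor is trivial.
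\end{lemma}
\begin{proof}
We choose forms $h_1,\dots,h_r$ of the same degree $\delta\geq1$ with rational coefficients, such that $Y=\overline{Y}\setminus V(h_1,\dots,h_r)$. Let $(y_0:y_1:\dots:y_r:y'_1:\dots:y'_r)$ be coordinates on $\PP^{2r}$ and define
\[s:=y_0\sum_ih_iy_i,\qquad t:=y_0\sum_ih_iy'_i.\]
We embed $\overline{Y}\times\PP^{2r}$ into a projective space by $s$, $t$ and all monomials of bidegree $(\delta,2)$. Let $\ia$ be the ideal of the image. Then $Z$ is the punctured cone over $Y':=(Y\times\Af^{2r})\setminus\{s=t=0\}$.

Over the part of $Y\times\Af^{2r}$ where $h_i\neq0$, the punctured cone is trivialized by the coordinate $h_iy_0^2$, and $s$ and $t$ can replace $y_i/y_0$ and $y'_i/y_0$ as coordinates. Thus, $Z$ is smooth over $\Spec K[s,t]$, and $\{s=t=0\}$ has codimension $2$ in each fibre over $Y$. If a homogeneous coordinate $x_0$ has no zero on $Y$, then $x_0^\delta y_0^2$ trivializes the torsor.
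\end{proof}

\begin{theorem}\label{main}
Let $Y$ be a normal quasi-affine variety. Then there is a commutative pattern group $U_E\subseteq\GL_n$, such that $K[Y]$ is a quotient of the $K$-algebra $K[\N_n^{(k)}]^{U_E}$ for every $k\geq2$.
\end{theorem}
\begin{proof}
Removing the singular locus does not change $K[Y]$, so we may assume that $Y$ is smooth.

We may also assume that $Y$ is defined over $\QQ$. Indeed, there are a smooth finitely generated $\QQ$-subalgebra $D\subseteq K$ and a smooth quasi-affine $D$-scheme $\mathcal{Y}$ of finite type with $Y=\mathcal{Y}\otimes_DK$. The field $K$ is flat over $D$, so $K[Y]=\Os(\mathcal{Y})\otimes_DK$. This ring is a quotient of $\Os(\mathcal{Y})\otimes_{\QQ}K$, the ring of functions on the smooth quasi-affine variety $\mathcal{Y}\otimes_{\QQ}K$.

We embed $Y$ into an affine space and apply Lemma \ref{prepare}. Then $K[Z]=K[Y\times\Af^{2r}\times\Gm]$, and Theorem \ref{slice} and Corollary \ref{cone} provide the first two of the surjections
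\[K[\N_n^{(k)}]^{U_E}\xrightarrow{~\iota^*~}R_A\xrightarrow{~\psi~}K[Z]\longrightarrow K[Y].\qedhere\]
\end{proof}

Together with Theorem \ref{winkel}, this proves the result stated in the introduction.

\begin{corollary}\label{allinv}
Let $V$ be an irreducible normal variety and let $K\subseteq L\subseteq K(V)$ be a field. Then there is a commutative pattern group $U_E\subseteq\GL_n$, such that $K[V]\cap L$ is a quotient of $K[\N_n^{(k)}]^{U_E}$ for every $k\geq2$. In particular, this holds for the invariant ring $K[V]^G$ of every group $G$ of automorphisms of $V$.
\end{corollary}

Note that the same holds for the nilpotent cones of symplectic and orthogonal groups. If $\GL_n$ is a Levi subgroup of such a group, then $U_E$ is normalized by a maximal torus and $K^{n\times n}$ is a $\GL_n$-direct summand of the Lie algebra. The proof of Theorem \ref{slice} then applies without change.

\section{About separation by invariants}\label{separation}
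A set of invariants is called \textit{separating} if it distinguishes any two points that are distinguished by some invariant. For every group action on an affine variety, a finite separating set exists by noetherianity \cite[Theorem 2.3.15]{DK1}. Such sets are the usual substitute for generators when the invariant ring is not finitely generated. We show that they cannot be computed for the groups
\[H=\lambda(\Gm)\cdot U_E,\]
where $\lambda$ is a diagonal one-parameter subgroup. These groups are connected and normalized by the diagonal torus, and they are specified by a bipartite graph and a vector of integers. By Lemma \ref{restrict}, it does not matter whether invariants are taken on $\N_n^{(2)}$, on the nilpotent cone or on $K^{n\times n}$.

\subsection{A reduction}
\begin{proposition}\label{transfer}
Let $Y$ be a smooth quasi-projective variety defined over $\QQ$ and let $p_1,p_2\in Y$ be rational points. Then there are a group $H=\lambda(\Gm)\cdot U_E\subseteq\GL_n$ and rational matrices $N_1,N_2\in\N_n^{(2)}$, such that the $H$-invariants separate $N_1$ and $N_2$ if and only if $K[Y]$ separates $p_1$ and $p_2$.
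\end{proposition}
\begin{proof}
We choose $Z$ by Lemma \ref{prepare}, then $A$ and $d$ by Corollary \ref{cone}, and then $E$, $\iota$ and $\lambda$ by Theorem \ref{slice}. The surjection $\psi\iota^*$ is $\Gm$-equivariant and therefore induces a surjection
\[K[\N_n^{(2)}]^H\rightarrow K[Z]^{\Gm}=K[Y']=K[Y\times\Af^{2r}].\]
There is a rational point $y\in\Af^{2r}$, such that $(p_1,y)$ and $(p_2,y)$ lie in $Y'$. We lift these to rational points $\tilde{p}_1,\tilde{p}_2\in Z$. Corollary \ref{cone} provides rational vectors $v^{(1)}$ and $v^{(2)}$, such that the value of an invariant at $N_i:=\iota(\tilde{p}_i,v^{(i)})$ is the value of its image at $(p_i,y)$.
\end{proof}

The next lemma expresses a question about the sections of one vector bundle as a question about all functions on a variety. The point is that sections of the higher symmetric powers do not interfere.

\begin{lemma}\label{derivative}
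Let $\E$ be a locally free sheaf on a smooth quasi-projective variety $V$, and let $\epsilon\neq0$ be a linear form on its fibre at a point $z$, all defined over $\QQ$. Then there are $Y$, $p_1$ and $p_2$ as in Proposition \ref{transfer}, such that $K[Y]$ separates $p_1$ and $p_2$ if and only if $\epsilon(\beta(z))\neq0$ for some $\beta\in H^0(V,\E)$.
\end{lemma}
\begin{proof}
Let $\PP:=\Proj_V\Sym(\E\oplus\Os_V\zeta)$. The sections of $\Os_{\PP}(l)$ are the expressions
\[\sigma=\beta_0\zeta^l+\beta_1\zeta^{l-1}+\dots+\beta_l,\qquad\beta_i\in H^0(V,\Sym^i\E),\]
which we regard as functions on the total space of $\E^*\oplus\Os_V$. We blow up the point $[\epsilon:1]$ above $z$ and let $\mathcal{L}$ be the pull-back of $\Os_{\PP}(1)$, twisted by the negative of the exceptional divisor. Then the sections of $\mathcal{L}^l$ are those $\sigma$ that vanish to order at least $l$ at $(\epsilon,1)$.

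Let $Y$ be the total space of $\mathcal{L}^{-1}$, so that $K[Y]=\bigoplus_{l\geq0}H^0(\mathcal{L}^l)$. Let $p_1$ be the zero vector and $p_2$ a non-zero rational vector in the fibre over the point $[0:1]$ above $z$. These points are separated if and only if, for some $l\geq1$, there is a section $\sigma$ of $\mathcal{L}^l$ with $\beta_0(z)\neq0$.

Given such a section, the derivative
\[\frac{\partial^{l-1}\sigma}{\partial\zeta^{l-1}}=(l-1)!\,(l\beta_0\zeta+\beta_1)\]
vanishes at $(\epsilon,1)$, and so $\epsilon(\beta_1(z))=-l\beta_0(z)\neq0$. Conversely, if $\epsilon(\beta(z))\neq0$, then $\epsilon(\beta(z))\zeta-\beta$ is a section of $\mathcal{L}$ as required.
\end{proof}

\subsection{Diophantine equations}
\begin{proposition}\label{dioph}
Let $\Pa$ be a polynomial in $r\geq1$ variables with integer coefficients. Then there are $V$, $\E$, $z$ and $\epsilon$ as in Lemma \ref{derivative}, such that $\epsilon(\beta(z))\neq0$ for some $\beta\in H^0(V,\E)$ if and only if $\Pa$ has a zero in $\mathbf{N}^r$.
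\end{proposition}
\begin{proof}
\textbf{Step 1: A linear form.} We write $\Pa(w)=\sum_{|\nu|\leq D}\Pa_\nu w^\nu$ with $D\geq1$ and define
\[k_i:=(D+1)^r+(D+1)^{i-1}\quad(1\leq i\leq r),\qquad e:=(D+1)^{r+1}+1.\]
Expansion in base $D+1$ shows that the numbers $\nu\cdot k=\sum_i\nu_ik_i$ with $|\nu|\leq D$ are distinct and smaller than $e-1$, whereas $\nu\cdot k\geq e-1$ for $|\nu|>D$. Let $\omega$ be the linear form on $K[u]/(u^{e-1})$ which sends $u^{\nu\cdot k}$ to $\nu!\,\Pa_\nu$ for $|\nu|\leq D$ and all other monomials to zero.

We choose polynomials $q_i\in\QQ[u]$ of degree $e^2$ with $q_i\equiv\exp(u^{k_i})$ modulo $u^{e-1}$. For a general choice, their product has no multiple root and does not vanish at $u=1$. With $q^w:=q_1^{w_1}\cdots q_r^{w_r}$, we have
\begin{equation}\label{value}
\omega(q^w)=\omega\Big(\exp\sum_iw_iu^{k_i}\Big)=\Pa(w)\qquad\textrm{for all }w\in\mathbf{N}^r.
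\end{equation}

\textbf{Step 2: A surface.} Let $C\subseteq\PP^2$ be the curve of degree $e$ that is parametrized by $(1:u^{e-1}:u^e)$. Its only singular point is the cusp $u=0$, and the first coordinate line meets it in the divisor $e\cdot\infty$. The coordinate ring $\Gamma=K[u^{e-1},u^e]$ of $C\setminus\{\infty\}$ fulfills
\[u^{e^2}K[u]\subseteq\Gamma\subseteq K+u^{e-1}K[u].\]
Let $S$ be the blow-up of $\PP^2$ in the $re^2$ zeros of $q_1\cdots q_r$ on $C$. We denote by $h$ the class of a line and by $E_i$ the sum of the exceptional curves above the zeros of $q_i$. The strict transform of $C$ is isomorphic to $C$ and has the class $eh-\sum_iE_i$; we denote it by $C$ as well.

The divisor $L_i:=eh-E_i$ is nef, because it is the pull-back of an irreducible curve of self-intersection zero on the blow-up in the zeros of $q_i$. We put $L(w):=\sum_iw_iL_i$. Since $K_S+3h=\sum_iE_i$, Kawamata--Viehweg vanishing gives $H^1(S,\sum_iE_i+L(w))=0$ for all $w\in\mathbf{N}^r$. Applied to $w$ and to $w+(1,\dots,1)$, this reads
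\begin{equation}\label{vanish}
H^1(S,~eh+L(w)-C)=0\qquad\textrm{and}\qquad H^1(S,~reh+L(w))=0.
\end{equation}

\textbf{Step 3: An ideal sheaf.} The space
\[\mathfrak{i}:=\{u^{e^2}g\mid g\in K[u],~\omega(g)=0\}\]
is an ideal of $\Gamma$, since $\Gamma$ acts by scalars on $K[u]/(u^{e-1})$. It defines a finite subscheme which is supported at the cusp. Let $\mathcal{I}\subseteq\Os_S$ be the ideal sheaf of this subscheme.

The sections of $eh+L(w)$ on $C$ are the polynomials in $\Gamma$ of degree at most $e^2+e^2|w|$ that are divisible by $q^w$. If such a polynomial lies in $\mathfrak{i}$, then it is divisible by $u^{e^2}q^w$ and therefore a scalar multiple of it. By \eqref{value}, the polynomial $u^{e^2}q^w$ lies in $\mathfrak{i}$ if and only if $\Pa(w)=0$. By \eqref{vanish}, every section on $C$ extends to $S$. Thus, $\mathcal{I}(eh+L(w))$ has a section that does not vanish at the point $u=1$ of $C$ if and only if $\Pa(w)=0$.

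\textbf{Step 4: A vector bundle.} We replace $\mathcal{I}$ by a vector bundle by means of Serre's construction. The sheaf $\mathcal{E}xt^1(\mathcal{I}(eh),\Os_S(reh))$ has finite length. As $H^2(S,(r-1)eh)=0$, a basis of its sections lifts to global extension classes. Together, these define an exact sequence
\[0\rightarrow\Os_S(reh)^{\oplus p}\rightarrow\E_S\rightarrow\mathcal{I}(eh)\rightarrow0\]
with $\mathcal{E}xt^1(\E_S,\Os_S)=0$. A torsion-free sheaf on a smooth surface has projective dimension at most $1$, so $\E_S$ is locally free. By \eqref{vanish}, every section of $\mathcal{I}(eh+L(w))$ lifts to $\E_S(L(w))$.

Let $V$ be the total space of $\bigoplus_i\Os_S(-L_i)$ and let $\E$ be the pull-back of $\E_S$. Then
\[H^0(V,\E)=\bigoplus_{w\in\mathbf{N}^r}H^0(S,\E_S(L(w))).\]
Let $z\in V$ be a rational point above $u=1$ whose $r$ components are non-zero, and let $\epsilon$ be the linear form induced by $\E_S\rightarrow\mathcal{I}(eh)$ on the fibre at $z$. All of these data are defined over $\QQ$, and Step 3 shows that they have the required property.
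\end{proof}

\begin{theorem}\label{undec}
There is no algorithm which decides, given a group $H=\lambda(\Gm)\cdot U_E\subseteq\GL_n$ and rational matrices $N_1,N_2\in\N_n^{(2)}$, whether $N_1$ and $N_2$ are separated by an $H$-invariant. Consequently, no algorithm computes finite separating sets for these groups, and no computable function of $E$ and $\lambda$ bounds the degree that is needed for separation.
\end{theorem}
\begin{proof}
Proposition \ref{dioph}, Lemma \ref{derivative} and Proposition \ref{transfer} assign data $(H,N_1,N_2)$ to a polynomial $\Pa$, such that $N_1$ and $N_2$ are separated if and only if $\Pa$ has a zero in $\mathbf{N}^r$. This assignment is computable. The blow-ups, extension classes, projective embeddings, closures, syzygies and regularities are obtained by Gr\"obner basis calculations over $\QQ$. The polynomials $q_i$, the data in \eqref{jacobi} and the rational points are found by enumeration, and the network of Section \ref{networks} is explicit. Hence the first assertion follows from the unsolvability of Hilbert's tenth problem.

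A finite separating set would decide the question by evaluation. A degree bound would provide such a set, since the invariants of bounded degree can be calculated by linear algebra.
\end{proof}

Note that our proof of Theorem \ref{undec} needs the torus $\lambda(\Gm)$; we do not know whether separation is undecidable for pattern groups themselves. Nor do we decide whether the pattern groups with finitely generated invariants can be recognized by an algorithm, which is a special case of the second problem posed in the introduction of \cite{DK2}.

\end{document}
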